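# Modular graph functions have single-valued coefficients: the conjectures of Zerbini and Brown

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every coefficient in the cusp expansion of every genus-one modular graph function is a single-valued multiple zeta value, and that the Laurent polynomial has uniform weight. This settles Zerbini's conjecture. We also prove Brown's conjecture that these functions are equivariant iterated Eisenstein integrals with single-valued coefficients, and we extend the coefficient statement to all absolutely convergent modular graph forms. The main tool is the Enriquez–Etingof connection on powers of the universal vector extension of an elliptic curve.

## 1. Introduction

For $\tau$ in the upper half-plane $\mathfrak H$, put
$$q=e^{2\pi i\tau},\qquad T=4\pi\operatorname{Im}\tau,\qquad \Lambda=2\pi i(\mathbb Z+\tau\mathbb Z),\qquad E=\mathbb C/\Lambda .$$
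Let $d\mu$ be the Haar probability measure on $E$. The characters of $E$ are $\chi_p(w)=e^{(\bar pw-p\bar w)/T}$, $p\in\Lambda$. For integers $a,b\ge0$, not both zero, define $g_{a,b}$ by the Fourier series
$$g_{a,b}(w)=T^b\sum_{p\in\Lambda\setminus 0}\frac{\chi_p(w)}{p^a\bar p^{\,b}} .$$
Then $G=g_{1,1}$ is the Green function of $E$.

Let $\Gamma$ be a directed multigraph without self-loops on the vertices $1,\dots,n$. Each edge $\ell$ goes from $i_\ell$ to $j_\ell$ and carries a label $(a_\ell,b_\ell)$. The associated *modular graph form* is
$$C_\Gamma(\tau)=\int_{E^{n-1}}\prod_\ell g_{a_\ell,b_\ell}(w_{i_\ell}-w_{j_\ell})\,d\mu(w_2)\cdots d\mu(w_n).$$
If all labels are $(1,1)$, it is a *modular graph function* [DGGV]. These functions arise in the low-energy expansion of one-loop closed string amplitudes.

Let $\mathcal Z^{sv}=\sum_d\mathcal Z^{sv}_d$ be the $\mathbb Q$-algebra of single-valued multiple zeta values, where $d$ is the weight (see §2). Write $\mathbb G_{2l}=-\frac{B_{2l}}{4l}+\sum_{m\ge1}\sigma_{2l-1}(m)q^m$.

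### Previous results

Zerbini [Z1, Z2] showed that modular graph functions have expansions in $T^{\pm1},q,\bar q$ whose coefficients are conical sums, hence cyclotomic multiple zeta values. He conjectured that only single-valued multiple zeta values occur; see also [DGGV]. For the Laurent polynomial (the $q^0\bar q^0$ term), this was proved for two-vertex graphs by D'Hoker–Green [DG] and Zagier–Zerbini [ZZ]. Further special cases and evidence are in [DD, GKS, VZ].

Brown [B2] constructed a $\mathcal Z^{sv}$-algebra $\mathcal{MI}^E$ of equivariant iterated Eisenstein integrals. He conjectured that $\mathcal{MI}^E[T^{\pm1}]$ contains all modular graph functions, and suggested an approach through the bar complex of [BL]. Examples of depth two and three were verified in [D+].

In lectures of 2018–19, Panzer [P] announced that modular graph functions are single-valued iterated Eisenstein integrals, by a reduction to elliptic multiple zeta values. I know of no published proof. The recent paper [SST] cites that announcement and still describes the single-valuedness of the expansion coefficients as conjectural.

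### New results

**Theorem A.** *Suppose all $a_\ell,b_\ell\ge1$, and put $B=\sum_\ell b_\ell$. Then*
$$C_\Gamma=\sum_{\nu}\sum_{m,l\ge0}c_{\nu,m,l}\,T^\nu q^m\bar q^{\,l},$$
*with finitely many $\nu\in\mathbb Z$, where*
$$c_{\nu,0,0}\in\mathcal Z^{sv}_{B-\nu},\qquad c_{\nu,m,l}\in\sum_{d\le B-\nu}\mathcal Z^{sv}_d .$$

**Theorem B.** *Under the same hypothesis, $C_\Gamma\in\mathcal{MI}^E[T^{\pm1}]$.*

**Theorem C.** *Allow labels $(a,0)$ and $(0,b)$, and suppose that the integral $C_\Gamma$ converges absolutely. Then $C_\Gamma$ is a polynomial in $\mathbb G_2,\mathbb G_4,\mathbb G_6$ and their conjugates, with coefficients in $\mathcal{MI}^E[T^{\pm1}]$. In particular, all its expansion coefficients lie in $\mathcal Z^{sv}$.*

I do not claim priority for the bare statement that modular graph functions are iterated Eisenstein integrals. The new content is the proof that, for all graphs and all Fourier modes, the constants lie in $\mathcal Z^{sv}$. No transcendence conjecture is used.

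### Method

Following a suggestion of Deligne, Enriquez and Etingof [EE] pull unipotent connections back to the universal vector extension $E^\#$. There the universal connection lives on a *trivial* bundle, and its Lie algebra is graded, defined over $\mathbb Q$ and independent of $\tau$.

We restrict this connection to the compact torus in $E^\#$ and compare it with its complex conjugate. Since both bundles are trivial, the comparison is a single-valued function $\mathcal L$, together with an automorphism $\mathsf s$ of the Lie algebra. Three facts then give Theorem A:

1. The mean of $\mathcal L$ over $E$ is a universal polynomial expression in $\mathsf s$ (§4).
2. Adding a puncture changes $\mathsf s$ only through $\mathcal L$ and the single-valued associator (§5).
3. For one puncture, $\mathsf s$ can be computed at the cusp (§6).

The construction of $\mathcal L$ follows Brown's genus-zero construction [B1]; one-variable elliptic versions appear in [BBM, SST]. The doubling maps in §5 come from [CEE]. The link between integrals of Green functions and the real structure on the fundamental group goes back to Goncharov [G].

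## 2. Single-valued solutions

Our Lie algebras are defined over $\mathbb Q$ and positively graded by *degree*, with finite-dimensional pieces. We complexify and complete them without changing notation. A bar conjugates coefficients. Limits and estimates are taken coefficient by coefficient. "Log-bounded" means bounded by a power of the logarithm of the distance to the singularity, and $O^*(\epsilon)$ means $O(\epsilon|\log\epsilon|^A)$ for some $A$.

Let $\Omega$ be a smooth flat $\mathfrak g$-valued one-form. A *solution* is a multivalued $\exp\mathfrak g$-valued function $L$ with $dL=\Omega L$. Continuation along a loop replaces $L$ by $Lm$, and these $m$ form a group $\operatorname{Mon}(L)$. Call $\Omega$ *universal* if its monodromy identifies $\exp\mathfrak g$ with the complex prounipotent completion of the fundamental group.

Suppose that near $z=0$ the form $\Omega$ is $t\,dz/z$ plus a form with bounded coefficients. Then $z^{-t}L$ satisfies an equation with log-bounded coefficients. Hence $z^{-t}L=C+O^*(|z|)$ in sectors, for a constant $C$, and the local monodromy is $C^{-1}e^{2\pi it}C$. We write $L\sim z^tC$.

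**Lemma 1.** *Let $L$ be a solution for a universal form.*

(a) *There is a unique continuous automorphism $\mathsf s_L$ of $\mathfrak g$ with $\mathsf s_L(\bar m)=m$ for all $m\in\operatorname{Mon}(L)$. The function $\mathcal L=L\,\mathsf s_L(\bar L)^{-1}$ is single-valued.*

(b) *Let $g\in\exp\mathfrak g$ and $h=g\,\mathsf s_L(\bar g)^{-1}$. Replacing $L$ by $Lg^{-1}$ replaces $\mathsf s_L$ by $\operatorname{Ad}(h)\mathsf s_L$ and $\mathcal L$ by $\mathcal Lh^{-1}$.*

(c) *Let $L'$ be a solution for another universal form. If $\phi:\mathfrak g\to\mathfrak g'$ is defined over $\mathbb Q$ and $\phi\operatorname{Mon}(L)\subset\operatorname{Mon}(L')$, then $\mathsf s_{L'}\phi=\phi\,\mathsf s_L$.*

(d) *If a branch of $L$ satisfies $L\sim z^tC$ with $\bar t=t$, put $W=C\,\mathsf s_L(\bar C)^{-1}$. Then $\mathsf s_L(t)=-W^{-1}tW$ and $\mathcal L\sim|z|^{2t}W$.*

*Proof.* The prounipotent completion is defined over $\mathbb Q$, so the conjugate monodromy also identifies it with $\exp\mathfrak g$. Comparing the two identifications gives $\mathsf s_L$. Both $L$ and $\mathsf s_L(\bar L)$ then have monodromy $m$, which proves (a).

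Parts (b) and (c) are checked on the conjugate of the monodromy group, which is Zariski dense. For (d), apply (a) to $m=C^{-1}e^{2\pi it}C$ and substitute the result in the definition of $\mathcal L$. ∎

**Genus zero.** Let $H\sim z^{e_0}$ solve
$$H'=\Big(\frac{e_0}{z}+\frac{e_1}{z-1}\Big)H,$$
where $e_0,e_1$ generate a free Lie algebra. Lemma 1 gives an automorphism $\sigma$ and a function $\mathcal H$. For any branches, write $H\sim(z-1)^{e_1}\Phi_1$ at $1$ and $H\sim z^{e_0+e_1}\Phi_\infty$ at $\infty$. Then
$$\mathcal H\sim|z-1|^{2e_1}W_1,\qquad \mathcal H\sim|z|^{2(e_0+e_1)}W_\infty,\qquad W_\bullet=\Phi_\bullet\,\sigma(\bar\Phi_\bullet)^{-1}.$$

The function $\mathcal H$ is the only single-valued, log-bounded solution of the above equation in $\partial/\partial z$ with $\mathcal H\sim|z|^{2e_0}$. Indeed, the ratio of two such solutions is antiholomorphic and log-bounded, hence constant. So $\mathcal H$ is Brown's series of single-valued polylogarithms [B1]. By definition, $\mathcal Z^{sv}_d$ is the $\mathbb Q$-span of the coefficients of words of length $d$ in $W_1$.

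The substitution $z\mapsto z/(z-1)$ and uniqueness give
$$W_\infty(e_0,e_1)=W_1(e_0,-e_0-e_1).$$
So the coefficients of length $d$ in $W_\infty$ also lie in $\mathcal Z^{sv}_d$.

## 3. Connections on the universal vector extension

Analytically, $E^\#$ is the quotient of $\mathbb C^2\ni(w,c)$ by the translations $(2\pi i,0)$ and $(2\pi i\tau,1)$. Its regular algebraic functions are constant.

The Kronecker function is given, for $|\operatorname{Re}w|<T/2$, by
$$F(w,\alpha)=\tfrac12\coth\tfrac w2+\tfrac12\coth\tfrac\alpha2-2\sum_{m,l\ge1}q^{ml}\sinh(mw+l\alpha).\tag{1}$$
It satisfies $F(w+2\pi i\tau,\alpha)=e^{-\alpha}F(w,\alpha)$. Hence
$$k(w,c;\alpha)=e^{c\alpha}F(w,\alpha)-\frac1\alpha=\sum_{m\ge0}k_m(w,c)\,\alpha^m$$
defines rational functions $k_m$ on $E^\#$. The only pole of $k_m$ lies over $0\in E$, with polar part $c^m/(m!\,w)$. Also $\partial_ck_m=k_{m-1}$, where $k_{-1}=1$.

Let $\mathfrak t_n$ have generators $x_i,y_i$ of degree 1 and $t_{ij}=t_{ji}$ of degree 2. The relations, for distinct $i,j,l$, are
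$$[x_i,x_j]=[y_i,y_j]=0,\qquad [x_i,y_j]=-t_{ij},\qquad [x_i,y_i]=\sum_{j\ne i}t_{ij},$$
$$[x_l,t_{ij}]=[y_l,t_{ij}]=[x_i+x_j,t_{ij}]=[y_i+y_j,t_{ij}]=0 .$$
They imply $[t_{ij},t_{il}+t_{jl}]=0$, and that $t$'s with disjoint indices commute.

**Fact 1** ([EE], building on [Bez, CEE]). *On the complement of the preimages of the diagonals in $(E^\#)^n$, the form*
$$\boldsymbol\Omega=\sum_i(x_i\,dc_i+y_i\,dw_i)+\sum_{i<j}k(w_i-w_j,c_i-c_j;\operatorname{ad}x_i)(t_{ij})\,d(w_i-w_j)$$
*is flat and universal.*

This is $-\omega$ in [EE], after changing the signs of $c_i,y_i$ and rescaling by $2\pi i$. Each summand of the second sum is symmetric in $i$ and $j$.

The equation $c=r(w):=-(w+\bar w)/T$ defines a smooth section of $E^\#\to E$. We pull everything back by this section and write $k_m(w)=k_m(w,r(w))$. These are the kernels of [BL]. As distributions,
$$(\partial_{\bar w}+\alpha/T)(e^{r\alpha}F)=T^{-1}\sum_p\chi_p .$$
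So $e^{r\alpha}F=\sum_p\chi_p/(\alpha-p)$, that is,
$$k_m=-g_{m+1,0}.\tag{2}$$

Fix distinct points $w_1,\dots,w_n\in E$. Let $\mathfrak f_n$ be generated by $x,y,t_1,\dots,t_n$ with the single relation $[x,y]=\sum t_i$. Put
$$t_{i,m}=(\operatorname{ad}x)^mt_i,\qquad Y=y-\frac xT,\qquad K=Y+\sum_{i,m}k_m(w-w_i)\,t_{i,m}.$$
The form
$$\Omega_n=K\,dw-\frac xT\,d\bar w$$
on $E\setminus\{w_1,\dots,w_n\}$ is flat, because $\partial_ck_m=k_{m-1}$. Near $w_i$ it is $t_i\,dw/(w-w_i)$ plus a bounded form.

Let $\mathfrak n$ be the ideal generated by the $t_i$. Modulo $\mathfrak n$, the two cycles of $E$ have monodromies
$$e^{2\pi iy}\quad\text{and}\quad e^{x+2\pi i\tau y}.\tag{3}$$
A small loop around $w_i$ has monodromy conjugate to $e^{2\pi it_i}$. So the monodromy induces an isomorphism on complexified abelianizations. Both the fundamental group and $\mathfrak f_n$ are free, so $\Omega_n$ is universal.

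Define $\jmath:\mathfrak f_n\to\mathfrak t_{n+1}$ by $(x,y,t_i)\mapsto(x_{n+1},y_{n+1},t_{n+1,i})$. Then $\jmath\Omega_n$ is the restriction of $\boldsymbol\Omega$ to the fibre in which only the last point moves.

**Lemma 2.** *The map $\jmath$ is injective.*

*Proof.* The fundamental group of the fibre is a free normal subgroup, of rank at least 2, of the pure braid group of $E$. The braid group acts unipotently on its abelianization: it fixes the classes of the loops around the punctures and acts trivially on $H_1(E)$.

So the action on the Malcev Lie algebra of the fibre extends to the prounipotent completion of the braid group. By universality we get a map $\mathfrak t_{n+1}\to\operatorname{Der}\mathfrak f_n$ whose composite with $\jmath$ is $\operatorname{ad}$. Since $\mathfrak f_n$ has no centre, $\jmath$ is injective. ∎

Put $\lambda=\eta(\tau)^2$, where $\eta$ is Dedekind's function. Let $L_n$ be the solution for $\Omega_n$ with
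$$L_n\sim(\lambda(w-w_1))^{t_1},$$
and let $\mathsf s_n$ and $\mathcal L_n(w)$ be given by Lemma 1. Then $\mathsf s_n(t_1)=-t_1$. By Lemma 1(b), neither $\mathsf s_n$ nor $\mathcal L_n$ depends on the argument of $\lambda$ or on the branch. They are therefore single-valued, translation-invariant functions of the points.

By Lemma 1(d), $\mathsf s_n$ preserves $\mathfrak n$. By (3),
$$\mathsf s_n(y)\equiv-y,\qquad \mathsf s_n(x)\equiv x-Ty\pmod{\mathfrak n}.$$
Taking $w_1=0$, we have $L_n\equiv e^{rx+wy}\equiv\mathsf s_n(\bar L_n)$. Hence
$$\mathcal L_n\in\exp\mathfrak n,\qquad \xi:=-\mathsf s_n(x)/T\in Y+\mathfrak n .$$
Since $\partial_w\bar L_n=-(x/T)\bar L_n$, we obtain
$$\partial_w\mathcal L_n=K\mathcal L_n-\mathcal L_n\,\xi.\tag{4}$$
The function $\mathcal L_n$ is log-bounded, so the right side is integrable and the boundary terms on small circles tend to zero. Thus (4) holds on all of $E$ in the sense of distributions.

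## 4. Averaging over the torus

The Lie algebra $\mathfrak f_n$ is free on $x,Y,t_2,\dots,t_n$. By Lazard elimination, $\mathbb CY\oplus\mathfrak n$ is free on the $(\operatorname{ad}x)^mY$ and the $t_{i,m}$ with $i\ge2$. Since $(\operatorname{ad}x)^{m+1}Y=\sum_it_{i,m}$, it is also free on the letters
$$Y,\qquad t_{i,m}\quad(1\le i\le n,\ m\ge0).$$
Every term of (4) is a series in these letters. Write $X[u]$ for the coefficient of a word $u$ in a series $X$.

Let $\mathfrak m$ be the space of series in which every word contains some $t_{i,m}$. Then $\mathcal L_n-1$ and $\xi-Y$ lie in $\mathfrak m$. Let $\delta$ be the linear map that deletes an initial $Y$ from a word and kills all other words. Put $Q(X)=\delta(X\xi)$.

**Proposition 3.** *The operator $Q$ preserves $\mathfrak m$ and is nilpotent on it modulo each degree. Moreover,*
$$\int_E\mathcal L_n\,d\mu=1+\sum_{l\ge0}Q^l\big(\delta(\xi-Y)\big).\tag{5}$$

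*Proof.* Write $Q(X)=\delta(XY)+\delta(X(\xi-Y))$. On $\mathfrak m$, the first operator moves an initial $Y$ to the end of the word and kills words that begin with some $t_{i,m}$. So it preserves degree and is nilpotent in each degree. The second operator raises degree. This proves the first claim.

Let $M=\int\mathcal L_n\,d\mu$. Integrating (4) gives
$$0=YM+\sum_{i,m}t_{i,m}\int_E k_m(w-w_i)\mathcal L_n\,d\mu-M\xi .$$
Applying $\delta$ kills the middle sum, so $M=Q(M)$. Equivalently, $(1-Q)(M-1)=\delta(\xi-Y)$. Since $M-1\in\mathfrak m$, formula (5) follows. ∎

**Lemma 4.** *For $a,b\ge1$ and $u_b=Y^{b-1}t_{i,a-1}$,*
$$g_{a,b}(w-w_i)=-\mathcal L_n[u_b](w)+\int_E\mathcal L_n[u_b]\,d\mu .$$

*Proof.* Take the coefficient of $u_b$ in (4). Up to the additive constant $-\xi[u_b]$, the derivative $\partial_w\mathcal L_n[u_b]$ equals $\mathcal L_n[u_{b-1}]$ if $b\ge2$, and $-g_{a,0}(w-w_i)$ if $b=1$. Also $\partial_wg_{a,b}=g_{a,b-1}$. Now compare nonconstant Fourier coefficients, by induction on $b$. ∎

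### Weights

Give all generators $x,x_i$ weight 0, and all other generators (the $y$'s, the $t$'s and $e_0,e_1$) weight 1.

A *weighted algebra* is a $\mathbb Q$-algebra of functions $\mathcal S=\sum_{d\in\mathbb Z}\mathcal S^d$ with $\mathcal S^d\mathcal S^{d'}\subset\mathcal S^{d+d'}$. The sum need not be direct. A series is *$\mathcal S$-pure of weight $e$* if, in a rational homogeneous basis, its coefficients in weight $d$ lie in $\mathcal S^{d-e}$. An automorphism is *$\mathcal S$-pure* if it sends each generator to a pure series of the same weight. Weights add under products.

Let $\mathcal S_1$ be the smallest weighted algebra of functions of $\tau$ such that:

- $T^{\pm1}$ has weight $\pm1$;
- $\mathcal Z_d^{sv}$ has weight $d$;
- $\mathsf s_1$ is pure.

The substitution $y\mapsto Y$ and its inverse are pure. So purity can be tested on words in $Y$ and the $t_{i,m}$, each letter having weight 1.

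Inductively, let $\mathcal S_{n+1}^d$ be the span of the functions
$$f(\tau,w_1,\dots,w_n)\,\mathcal L_n[u](w_{n+1}),\qquad f\in\mathcal S_n^{\,d-\operatorname{wt}(u)}.$$
Since $\mathcal L_n$ is group-like, its coefficients satisfy the shuffle relations. So $\mathcal S_{n+1}$ is a weighted algebra containing $\mathcal S_n$.

## 5. Adding a puncture

**Proposition 5.** *For every $n$, the automorphism $\mathsf s_n$ is $\mathcal S_n$-pure.*

Fix $w_1=0,w_2,\dots,w_n$ and add two moving points $v=w_{n+1}$ and $w=w_{n+2}$. We also use $v,w$ as indices. Define homomorphisms into $\mathfrak t_{n+2}$ by
$$\begin{aligned}
\iota_v&:(x,y,t_1,t_i)\mapsto(x_v,\ y_v,\ t_{v1}+t_{vw},\ t_{vi}),\\
\iota_w&:(x,y,t_1,t_i)\mapsto(x_w,\ y_w,\ t_{w1}+t_{vw},\ t_{wi}),\\
\phi&:(e_0,e_1)\mapsto(t_{w1},\ t_{vw}),
\end{aligned}$$
where $2\le i\le n$ and the first two maps have source $\mathfrak f_n$. Put $\mathbf t=t_{v1}+t_{w1}+t_{vw}$. The elements $t_{w1}$, $t_{v1}$ and $\mathbf t$ commute with the images of $\iota_v$, $\iota_w$ and $\phi$ respectively.

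**Lemma 6.** *There is a solution $\mathbf L$ for $\boldsymbol\Omega$ such that, for suitable branches,*
$$\lim_{w\to0}(\lambda w)^{-t_{w1}}\mathbf L(v,w)=\iota_vL_n(v),\tag{6}$$
$$\lim_{v\to0}(\lambda v)^{-t_{v1}}\mathbf L(v,w)=\iota_wL_n(w)\,\phi(\Phi_\infty),\tag{7}$$
$$\lim_{v\to0}(\lambda v)^{-\mathbf t}\,\mathbf L(v,zv)=\phi H(z).\tag{8}$$
*The limits are locally uniform in the remaining variable and commute with continuation in it.*

*Proof.* Let $\mathbf L$ be any solution. The function $(\lambda w)^{-t_{w1}}\mathbf L$ satisfies an equation whose $dw,d\bar w$ part is log-bounded and whose $dv,d\bar v$ part is $\iota_v\Omega_n+O^*(|w|)$. These bounds are locally uniform in $v$. So the limit in (6) exists as stated and solves the same equation as the right side. The same argument applies to (7).

Near $v=w=0$ we have
$$\boldsymbol\Omega=t_{v1}\frac{dv}v+t_{w1}\frac{dw}w+t_{vw}\frac{d(w-v)}{w-v}+\beta
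=\mathbf t\,\frac{dv}v+\phi\Big(\frac{e_0}z+\frac{e_1}{z-1}\Big)dz+\beta,$$
where $z=w/v$ and $\beta$ has bounded coefficients in $dv,d\bar v,dw,d\bar w$. In the coordinates $(v,z)$, the $dz,d\bar z$ part of $\beta$ is $O(|v|)$. So the argument also applies to (8). It remains to match the three constants of integration.

The function $\mathbf H=\phi H(w/v)\,(\lambda v)^{\mathbf t}$ is a solution for $\boldsymbol\Omega-\beta$. Work in the real quadrant $v>0>w$. There the coefficients of $\mathbf H^{\pm1}$ are bounded by powers of $|\log v|+|\log|w||$. The function $U=\mathbf H^{-1}\mathbf L$ satisfies $dU=(\mathbf H^{-1}\beta\mathbf H)U$.

Put $\epsilon=\max(v,|w|)$. Join $(v,w)$ to $(\epsilon,-\epsilon)$ by a segment parallel to an axis, and continue along a segment to the origin. On this path, each coefficient of $\mathbf H^{-1}\beta\mathbf H$ has absolute integral $O^*(\epsilon)$. So $U$ has a limit as $(v,w)\to(0,0)$ in the quadrant. Normalize $\mathbf L$ so that this limit is 1.

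Then (8) holds for $z<0$, hence everywhere. Choose branches with $\log z=\log(\lambda w)-\log(\lambda v)$. With $\mathbf H$ in place of $\mathbf L$, the limits in (6) and (7) are
$$(\lambda v)^{\iota_v t_1}\quad\text{and}\quad(\lambda w)^{\iota_w t_1}\phi(\Phi_\infty).$$
Since $U\to1$, the limits for $\mathbf L$ have these asymptotics at $0$. This identifies them with the right sides of (6) and (7). ∎

*Proof of Proposition 5.* The case $n=1$ holds by definition. Assume the statement for $n$.

By Fact 1, the automorphism $\mathbf s=\mathsf s_{\mathbf L}$ of $\mathfrak t_{n+2}$ is defined. By Lemma 6, $\operatorname{Mon}(\mathbf L)$ contains $\iota_v\operatorname{Mon}(L_n)$ and $\phi\operatorname{Mon}(H)$. Likewise $\operatorname{Mon}(\mathbf L\,\phi(\Phi_\infty)^{-1})$ contains $\iota_w\operatorname{Mon}(L_n)$. Lemma 1(b),(c) gives, in turn,
$$\mathbf s\,\iota_v=\iota_v\,\mathsf s_n,\qquad \mathbf s\,\phi=\phi\,\sigma,\qquad \mathbf s\,\iota_w=\operatorname{Ad}(\phi W_\infty)^{-1}\,\iota_w\,\mathsf s_n.\tag{9}$$

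Now freeze $v$. By (6),
$$\jmath L_{n+1}(w)=\mathbf L(v,w)\,\iota_vL_n(v)^{-1},$$
because both sides solve the same equation in $w$ with the same asymptotics. Lemma 1(b),(c) and the first identity of (9) give
$$\jmath\,\mathsf s_{n+1}=\operatorname{Ad}\big(\iota_v\mathcal L_n(v)\big)\,\mathbf s\,\jmath .$$
For $a\in\{x,y,t_2,\dots,t_n\}$ we have $\jmath(a)=\iota_w(a)$. Therefore
$$\jmath\,\mathsf s_{n+1}(a)=\operatorname{Ad}\big(\iota_v\mathcal L_n(v)\cdot\phi(W_\infty)^{-1}\big)\,\iota_w\,\mathsf s_n(a).\tag{10}$$

The right side is $\mathcal S_{n+1}$-pure of the same weight as $a$. By Lemma 2, $\jmath$ has a rational linear left inverse preserving degree and weight. So $\mathsf s_{n+1}(a)$ is pure. Finally $\mathsf s_{n+1}(t_1)=-t_1$, and $x,y,t_1,\dots,t_n$ generate $\mathfrak f_{n+1}$. ∎

**Corollary 7.** *Integration over $w_{n+1}$ maps $\mathcal S_{n+1}^d$ to $\mathcal S_n^d$. If all $a_\ell,b_\ell\ge1$, then $C_\Gamma\in\mathcal S_1^B$.*

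*Proof.* By Proposition 5, $\xi$ is $\mathcal S_n$-pure of weight 1. The map $\delta$ lowers weight by 1. So (5) shows that $\int\mathcal L_n\,d\mu$ is $\mathcal S_n$-pure of weight 0, which is the first claim.

By Lemma 4 and parity, $g_{a,b}(w_i-w_j)\in\mathcal S_n^b$ for $a,b\ge1$ and distinct $i,j\le n$. So the integrand of $C_\Gamma$ lies in $\mathcal S_n^B$. Its factors are log-bounded, so it is integrable. Now integrate over $w_n,\dots,w_2$ in turn. ∎

## 6. The cusp, and the proof of Theorem A

Let $n=1$, $w_1=0$ and $t=[x,y]$. Let $\epsilon_{2l}$ be the bihomogeneous derivation of $\mathfrak f_1$ with
$$\epsilon_{2l}(x)=(\operatorname{ad}x)^{2l}y,\qquad \epsilon_{2l}(t)=0 .$$
It is rational and raises weight by 1. We have $\epsilon_0(y)=0$ and $\epsilon_2=-\operatorname{ad}t$.

**Fact 2** (Enriquez [E1, Prop. 67], [E2, §1.2.3]). *Let $L^0\sim(-w)^t$ be a solution for $\Omega_1$. Its monodromy $m$ along a fixed loop satisfies*
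$$q\frac{dm}{dq}=\Big(\epsilon_0+\sum_{l\ge1}\frac{2\,\mathbb G_{2l}}{(2l-2)!}\,\epsilon_{2l}\Big)m .$$

(Enriquez's generators are $x/2\pi i$ and $-2\pi iy$.)

Since the argument of $\lambda$ is irrelevant, we may compute $\mathsf s_1$ from the solution $L^0\lambda^t$. We have $q\,d\log\lambda/dq=-2\mathbb G_2$. So the monodromies of $L^0\lambda^t$ satisfy
$$q\frac{dm}{dq}=\mathcal D(q)\,m,\qquad \mathcal D(q)=\epsilon_0+\sum_{l\ge2}\frac{2\,\mathbb G_{2l}}{(2l-2)!}\,\epsilon_{2l}.$$

The derivation $N=\mathcal D(0)$ is nilpotent modulo each degree. Hence this equation has a fundamental solution
$$J(\tau)=P(q)\,e^{2\pi i\tau N},\qquad P(0)=1,$$
with $P$ holomorphic in $|q|<1$. The values of $J$ are automorphisms, since $J(\tau)$ is the limit of $J(\tau)J(\tau')^{-1}e^{2\pi i\tau'N}$ as $\tau'\to i\infty$. The Taylor coefficients satisfy $(j-\operatorname{ad}N)P_j=\sum_{l\ge1}\mathcal D_lP_{j-l}$. So they are rational and never lower weight.

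Write each monodromy as $m(\tau)=J(\tau)m_\infty$. The automorphism $\mathsf s_\infty=J^{-1}\mathsf s_1\bar J$ sends each $\bar m_\infty$ to $m_\infty$, so it does not depend on $\tau$.

We have $\mathsf s_1(\tau+1)=\mathsf s_1(\tau)$, because $\Lambda$, $\Omega_1$ and $|\lambda|$ are unchanged. This gives $e^{2\pi iN}\mathsf s_\infty e^{2\pi iN}=\mathsf s_\infty$, that is, $\mathsf s_\infty N=-N\mathsf s_\infty$. Hence
$$\mathsf s_1(\tau)=J\,\mathsf s_\infty\,\bar J^{-1}=P(q)\,e^{-TN}\,\mathsf s_\infty\,P(\bar q)^{-1}.\tag{11}$$

**Proposition 8.** *Put $R=\frac{\operatorname{ad}x}{e^{\operatorname{ad}x}-1}(y)$, and define $\psi$ by $(e_0,e_1)\mapsto(t,R)$. Then*
$$\mathsf s_\infty(R)=-\psi(W_1)^{-1}R\,\psi(W_1),\qquad \mathsf s_\infty(e^x)=\psi(W_\infty)^{-1}e^x\,\psi(W_1).$$
*In particular, $\mathsf s_\infty$ is $\mathcal Z^{sv}$-pure.*

*Proof.* We repeat the degeneration argument of [CEE] (see also [E2, §1.2.4]). Take $\tau\in i\mathbb R$. Since $m(\tau)=e^{N\log q}m_\infty+O^*(q)$, we can read off $m_\infty$ from an asymptotic formula for $m(\tau)$ by setting $\log q=0$. Conjugation by $\lambda^t=q^{t/12}(1+O(q))$ does not affect the result, so we work with $L^0$.

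We have $L^0=e^{rx}X$, where $X$ is holomorphic and $X'=F(w,\operatorname{ad}x)(t)\,X$. On the strip $|\operatorname{Re}w|\le T/4$, the sum in (1) is $O(q^{1/2})$. Without that sum, the equation in the variable $z=1-e^w$ is the image under $\psi$ of the equation for $H$. Therefore
$$X=\psi H(1-e^w)+O^*(q^{1/2})$$
along the paths used below.

First take fixed loops in the annulus $q^{1/2}<|e^w|<q^{-1/2}$ that avoid $e^w=1$. They show that every element of $\psi\operatorname{Mon}(H)$ is some $m_\infty$. Hence $\mathsf s_\infty\psi=\psi\sigma$, and Lemma 1(d) gives the first formula.

Next let $e^w$ run along the negative real axis from $-q^{-1/2}$ to $-q^{1/2}$. This is a loop on $E$, along which $r$ increases by 1. Its monodromy is
$$\psi(\Phi_\infty)^{-1}\,q^{(t+R)/2}\,e^x\,q^{R/2}\,\psi(\Phi_1)+O^*(q^{1/2}).$$
So $m_\infty=\psi(\Phi_\infty)^{-1}e^x\psi(\Phi_1)$ for this loop. The identity $\mathsf s_\infty(\bar m_\infty)=m_\infty$ now gives the second formula.

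Finally, $\psi$ and the automorphism $(x,y)\mapsto(x,R)$ are rational and preserve weight. Purity follows. ∎

*Proof of Theorem A.* Since $N$ raises weight by exactly 1, the automorphism $e^{-TN}\mathsf s_\infty$ is pure over $\mathcal Z^{sv}[T]$. The series $P^{\pm1}$ are rational, have constant term 1 and never lower weight.

By (11), a matrix entry of $\mathsf s_1$ that raises weight by $d$ therefore has an expansion as in Theorem A, with $d$ in place of $B$. The same is true of the other generators of $\mathcal S_1$, and the property is compatible with products. So it holds for every element of $\mathcal S_1^B$. Now apply Corollary 7. ∎

*A check.* Kronecker's limit formula says that $G(w)=-\log|\lambda w|^2+o(1)$ at $0$. So $\mathcal L_1[t]=-G$, and Proposition 3 gives $\int G^2d\mu=2\,\xi[Ytt]$. Expanding (11) to degree 5 gives the Laurent polynomial $T^2/720+4\zeta(3)/T$. This is the known value for the two-edge graph [Z1].

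## 7. Proof of Theorem B

The group $\mathrm{SL}_2$ acts linearly on $x,y$, hence on $\mathfrak f_1$, and by conjugation on its endomorphisms. Put $\Theta=e^{2\pi i\tau\epsilon_0}$ and $I=\Theta^{-1}J$. Then $I$ is the transport of the KZB connection in the flat frame of $H_1(E)$. It takes values in the prounipotent group $\mathcal U$ whose Lie algebra is generated by the $(\operatorname{ad}\epsilon_0)^j\epsilon_{2l}$ with $l\ge2$. Its matrix entries lie in the $\mathbb C$-algebra $\mathcal I$ spanned by the iterated integrals of $1,\mathbb G_4,\mathbb G_6,\dots$.

For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathbb Z)$, define
$$\rho_\gamma:\quad x\mapsto ax+b\,(2\pi iy),\qquad 2\pi iy\mapsto cx+d\,(2\pi iy).$$
A function $f$ on $\mathfrak H$ with values in endomorphisms of $\mathfrak f_1$ is *equivariant* if $f(\tau)=\rho_\gamma f(\gamma\tau)\rho_\gamma^{-1}$ for all $\gamma$.

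We state Brown's results in our conventions. His holomorphic series is our $I$, and his $\mathbb L$ is $-T/2$.

**Fact 3** (Brown [B2], Theorems 1.1 and 1.2 and the construction proving them; see also [B3]). *There is an equivariant function $J^{\rm eqv}:\mathfrak H\to\mathcal U(\mathbb C)$ such that the entries of $I^{-1}J^{\rm eqv}$ lie in $\bar{\mathcal I}$. For each $\mathrm{SL}_2$-equivariant polynomial map $f$, defined over $\mathbb Q$, from $\mathcal U$ to a space of binary forms, write*
$$f(J^{\rm eqv})=\sum_{l,m}f_{l,m}(\tau)\,(x-2\pi i\tau y)^l(x-2\pi i\bar\tau y)^m .$$
*By definition, $\mathcal{MI}^E$ is the $\mathcal Z^{sv}$-span of all the $f_{l,m}$. It is an algebra, and its elements have expansions in $\mathcal Z^{sv}[[q,\bar q]][T^{\pm1}]$.*

**Fact 4** (Matthes [M, Thm. 3.1]). *The iterated integrals of a linearly independent family of modular forms are linearly independent over the ring of quasimodular forms. In particular, a quasimodular form that lies in $\mathcal I$ is constant.*

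Let $\kappa$ be the automorphism $(x,y)\mapsto(x,-y)$. It satisfies $\kappa\bar\rho_\gamma\kappa=\rho_\gamma$. Put
$$S=\Theta^{-1}\,\mathsf s_1\,\bar\Theta\,\kappa=I\,\mathsf s_\infty\,\bar I^{-1}\kappa .$$

**Step 1: $S$ is equivariant.** Put $\omega=c\tau+d$, and define
$$h=\Theta(\tau)\,\rho_\gamma\,\Theta(\gamma\tau)^{-1}:\qquad x\mapsto x/\omega,\qquad y\mapsto\omega y+\frac{c}{2\pi i}\,x .$$
It fixes $t$ and sends $Y(\gamma\tau)$ to $\omega Y(\tau)$.

Identify the curves for $\tau$ and $\gamma\tau$ by $w\mapsto w/\omega$. By (2), $k_m(w/\omega;\gamma\tau)=\omega^{m+1}k_m(w;\tau)$. So $h$ carries $\Omega_1(\gamma\tau)$ to $\Omega_1(\tau)$. The quantity $|\eta^2w|$ is invariant, so the normalizations also correspond. Hence $\mathsf s_1(\tau)=h\,\mathsf s_1(\gamma\tau)\,\bar h^{-1}$, which is the equivariance of $S$.

**Step 2: $Z=(J^{\rm eqv})^{-1}S$ is constant and commutes with $\mathrm{SL}_2$.** The function $Z$ is equivariant, with entries in $\bar{\mathcal I}$. So $Z'=\Theta\,\kappa\bar Z\kappa\,\Theta^{-1}$ has entries in $\mathcal I$ and satisfies
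$$Z'(\gamma\tau)=h^{-1}Z'(\tau)\,h .$$

Here $h$ is the map $(x,y)\mapsto(x/\omega,\omega y)$ followed by $y\mapsto y+\frac{c}{2\pi i\omega}x$. So each entry $f$ of $Z'$ in a bihomogeneous basis satisfies
$$\omega^{-\nu}f(\gamma\tau)=\sum_jf_j(\tau)\,(c/\omega)^j$$
for some integer $\nu$. The sum is finite, and the $f_j$ are fixed linear combinations of entries of $Z'$. All entries are holomorphic, 1-periodic and of polynomial growth at $i\infty$. Thus they are quasimodular forms, and they are constant by Fact 4.

The constant $Z'$ commutes with every $h$. As $\gamma$ and $\tau$ vary, the maps $h$ generate a Zariski dense subgroup of a Borel subgroup of $\mathrm{SL}_2$. In a finite-dimensional representation, a vector fixed by a Borel subgroup is fixed by $\mathrm{SL}_2$. So $Z'$ commutes with $\mathrm{SL}_2$. Hence $\kappa\bar Z\kappa=Z'$, which proves the claim.

**Step 3: conclusion.** We have $\Theta\kappa\bar\Theta^{-1}=e^{-T\epsilon_0}\kappa$. So Step 2 gives
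$$\mathsf s_1=(\Theta J^{\rm eqv}\Theta^{-1})\;Z\;e^{-T\epsilon_0}\kappa.\tag{12}$$
For $f$ as in Fact 3,
$$f(\Theta J^{\rm eqv}\Theta^{-1})=\sum f_{l,m}\,x^l(x-Ty)^m .$$
Decompose the endomorphisms of each degree truncation of $\mathfrak f_1$ into irreducible representations over $\mathbb Q$. We see that the entries of the unipotent matrix $\Theta J^{\rm eqv}\Theta^{-1}$, and so of its inverse, lie in $\mathcal{MI}^E[T]$.

Solve (12) for $Z$. By §6 and Fact 3, the entries of $Z$ have expansions with coefficients in $\mathcal Z^{sv}$. Being constant, they lie in $\mathcal Z^{sv}$.

Now (12) shows that $\mathcal S_1\subset\mathcal{MI}^E[T^{\pm1}]$. Corollary 7 completes the proof. ∎

## 8. Proof of Theorem C

Let $k_m^{(l)}(w)$ be the restriction to $c=r(w)$ of $\partial_w^lk_m(w,c)$. Let $\mathcal O_n$ be the algebra generated over $\mathbb Q[T^{\pm1},\mathbb G_2,\mathbb G_4,\mathbb G_6]$ by the $k^{(l)}_m(w_i-w_j)$ with distinct $i,j\le n$. Let $\mathcal A_n$ be the algebra generated by $\mathcal O_n$, $\bar{\mathcal O}_n$ and $\mathcal S_n$.

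By (2) and $g_{0,b}=(-T)^b\,\overline{g_{b,0}}$, the integrand of $C_\Gamma$ lies in $\mathcal A_n$. We show that a regularized integral over $w=w_{n+1}$ maps $\mathcal A_{n+1}$ to $\mathcal A_n$. Write $\partial=\partial/\partial w$ on $E$. Then
$$\partial k_m^{(l)}=k_m^{(l+1)}-k_{m-1}^{(l)}/T,\qquad \partial\,\overline{k_m^{(l)}}=-\overline{k_{m-1}^{(l)}}/T.\tag{13}$$
So $\partial$ preserves $\mathcal O_{n+1}$ and is locally nilpotent on $\bar{\mathcal O}_{n+1}$. By (4), it also preserves $\mathcal A_{n+1}$.

**Step 1: partial fractions.** We claim that
$$\mathcal O_{n+1}=\mathcal O_n+\sum_{i,m}\mathcal O_n\,k_m(w-w_i)+\partial\mathcal O_{n+1}.\tag{14}$$

An element of $\mathcal O_{n+1}$ is the restriction of a rational function of $(w,c)\in E^\#$. Its Laurent coefficients at $w=w_i$ lie in $\mathcal O_n[c-r(w_i)]$, because the Laurent coefficients of $F$ at the origin lie in $\mathbb Q[\mathbb G_2,\mathbb G_4,\mathbb G_6]$.

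The polar part of $\partial_w^lk_m(w,c)$ is a nonzero rational multiple of $c^m/w^{l+1}$. So we can remove all poles by subtracting an $\mathcal O_n$-combination of translates of these functions. The remainder is regular on $E^\#$, hence constant. It lies in $\mathcal O_n$, since it is a Laurent coefficient. Now (13) gives (14).

**Step 2: local expansions.** Put $z=w-w_i$. We claim that each $f\in\mathcal A_{n+1}$ has a convergent expansion
$$f=\sum f^{(i)}_{a,b,l}\,z^a\bar z^{\,b}\,(\log|\lambda z|^2)^l,\qquad f^{(i)}_{a,b,l}\in\mathcal A_n,\tag{15}$$
with $a,b$ bounded below and $l$ bounded. Only the coefficients of $\mathcal L_n$ need an argument.

The function $e^{-r(z)x}L_n$ is holomorphic. It satisfies an equation with a simple pole of residue $t_i$ and with Laurent coefficients in $\mathcal O_n$. The Frobenius method gives $L_n=D\,(\lambda z)^{t_i}C$, where $D$ is a power series in $z,\bar z$ over $\mathcal O_n$ with constant term 1. By Lemma 1(d),
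$$\mathcal L_n=D\,|\lambda z|^{2t_i}\,V_i\;\mathsf s_n(\bar D)^{-1},\qquad t_iV_i+V_i\,\mathsf s_n(t_i)=0,$$
with $V_i\in\exp\mathfrak n$ and $V_1=1$.

Let $i>1$. The kernel of $\operatorname{ad}t_i$ in the free associative algebra is spanned by the powers of $t_i$. So the second equation determines $V_i$, degree by degree and polynomially over $\mathbb Q$, from $\mathsf s_n(t_i)$ and the numbers $V_i[t_i^l]=V_i[t_i]^l/l!$.

By Lemma 4 and the normalization at $w_1$, we have $\mathcal L_n[t_i]=G(w_1-w_i)-G(w-w_i)$. Kronecker's limit formula then gives $V_i[t_i]=G(w_1-w_i)\in\mathcal S_n$. So $V_i$ has coefficients in $\mathcal S_n$, and (15) follows.

**Step 3: finite parts.** For $f\in\mathcal A_{n+1}$, integrate $f\,d\mu$ over the complement of the discs $|\lambda(w-w_i)|<\epsilon$. Let $\langle f\rangle$ be the constant term in the expansion of the result in powers of $\epsilon$ and $\log\epsilon$. This functional is $\mathcal A_n$-linear and equals $\int f\,d\mu$ whenever $f$ is integrable.

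As in Schnetz's residue theorem [S], Stokes' formula and (15) give
$$\langle\partial f\rangle=-\frac1T\sum_if^{(i)}_{0,-1,0}\in\mathcal A_n.\tag{16}$$
For $f\in\mathcal O_{n+1}$ this is zero. So (14) and (2) give $\langle\mathcal O_{n+1}\rangle\subset\mathcal O_n$, and by conjugation $\langle\bar{\mathcal O}_{n+1}\rangle\subset\bar{\mathcal O}_n$.

**Step 4: closure.** Write $\equiv$ for congruence modulo series with coefficients in $\mathcal A_n$. We show that $\langle f\varphi\mathcal L_n\rangle\equiv0$ for all $f\in\mathcal O_{n+1}$ and $\varphi\in\bar{\mathcal O}_{n+1}$. We use induction on the least $e$ with $\partial^e\varphi=0$; the case $e=0$ is trivial.

Put $M=\langle\varphi\mathcal L_n\rangle$ and $M_{i,m}=\langle k_m(w-w_i)\varphi\mathcal L_n\rangle$. Apply (16) to $\varphi\mathcal L_n$. By (4) and the induction hypothesis,
$$YM+\sum_{i,m}t_{i,m}M_{i,m}-M\xi\equiv0 .$$
We have $\langle\varphi\rangle\in\mathcal A_n$ and $M-\langle\varphi\rangle\in\mathfrak m$. Applying $\delta$ gives $(1-Q)(M-\langle\varphi\rangle)\equiv0$, so $M\equiv0$ by Proposition 3. The words beginning with $t_{i,m}$ then give $M_{i,m}\equiv0$.

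For general $f$, we prove $\langle f\varphi\mathcal L_n[u]\rangle\in\mathcal A_n$ by a second induction, on the degree of $u$. By (14) and the cases just treated, we may assume $f=\partial f_1$. By (16) and the first induction hypothesis,
$$\langle\partial f_1\cdot\varphi\,\mathcal L_n[u]\rangle\equiv-\langle f_1\,\varphi\,\partial\mathcal L_n[u]\rangle .$$
By (4), $\partial\mathcal L_n[u]$ is a combination of coefficients of $\mathcal L_n$ of lower degree, with coefficients in $\mathcal O_{n+1}+\mathcal S_n$. It is zero for the empty word. This completes both inductions.

Thus $\langle\mathcal A_{n+1}\rangle\subset\mathcal A_n$. If $C_\Gamma$ converges absolutely, Fubini's theorem shows that the successive integrals agree almost everywhere with the successive finite parts. Hence $C_\Gamma\in\mathcal A_1$. Since $\mathcal S_1\subset\mathcal{MI}^E[T^{\pm1}]$, Theorem C follows. ∎
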